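\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=1in,right=1in,top=.9in,bottom=.9in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lp}{\mathcal{L}_p}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hur}{Hur}

\begin{document}

\title[Lifting braids in families]{Lifting braids in families and\\ the kernel of the lifting homomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the space of $d$-fold branched covers of the disk by a fixed connected oriented surface, with prescribed boundary values and taken up to isotopy of the surface, is $(d-3)$-connected. This range does not depend on the genus, and it is optimal when the genus is at least $d$. As an application, we determine the kernel of the lifting homomorphism for simple covers of the disk and of the sphere in every degree $d\geq4$.
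\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Hilden \cite{Hil} and Berstein--Edmonds \cite{BE79}, three sheets are enough to write every mapping class of a closed oriented surface as the lift of a braid under a simple branched cover of $S^2$, however large the genus is. Bais, Morgan and Zuddas \cite{BMZ} recently proved an analogue over $\mathbb{RP}^2$. These results leave two questions open. Which braids lift to the identity? And does a bounded number of sheets suffice for families of surfaces over bases of higher dimension? The first question has been answered in degree three \cite{BW} and in degree four \cite{Apo}. To our knowledge it has remained open in all higher degrees.

We approach both questions through one space. Let $S$ be a compact connected oriented surface with non-empty boundary, let $D$ be the disk, and fix an orientation-preserving $d$-fold covering $\partial S\to\partial D$. Let $X(S)$ be the space of all branched covers $S\to D$, simple or not, that extend this covering, up to isotopy of $S$ rel boundary. The mapping class group $\M(S)$ acts freely on $X(S)$, and the quotient is the Hurwitz space $\Hur(S)$. Our main result is the following.

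\begin{thm}\label{thm:1}
For every $d\geq2$ the space $X(S)$ is $(d-3)$-connected. Equivalently, the classifying map
\[\Hur(S)\longrightarrow B\M(S)\]
is $(d-2)$-connected. If $S$ has genus at least $d$, then $X(S)$ is not $(d-2)$-connected.
\end{thm}

The connectedness of $X(S)$ for $d\geq3$ is the disk version of Hilden's theorem. Simple connectedness identifies the kernel of the lifting homomorphism, as follows. Let $p$ be a simple branched cover of $D$ or of $S^2$, and let $\lambda_p$ be its lifting homomorphism, defined on the group $\Lp$ of liftable braids (Definition \ref{def:lift}). An arc $\alpha$ joining two branch points carries a transposition at each end. Let $h_\alpha$ be the half twist along $\alpha$, and let $N_p\subset\Lp$ be generated by
\begin{itemize}
\item[-] the braids $h_\alpha^3$, where the two transpositions do not commute;
\item[-] the braids $h_\alpha^2$, where the two transpositions are disjoint.
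\end{itemize}

\begin{thm}\label{thm:2}
Let $p$ be a connected oriented simple branched cover of degree $d\geq4$.
\begin{itemize}
\item[(a)] If $p\colon S\to D$ is a cover of the disk, then $\ker\lambda_p=N_p$. Hence $\M(S)\cong\Lp/N_p$.
\item[(b)] If $p\colon F\to S^2$ is a cover of the sphere and $F$ has genus $g\geq2$, then
\[\ker\lambda_p/N_p\;\cong\;\pi_1\Map_d(F,S^2),\]
where $\Map_d$ is the space of continuous maps of degree $d$. This group is a central extension of $\Z^{2g}$ by $\Z/2d$.
\end{itemize}
\end{thm}

Theorem \ref{thm:1} also answers the second question for surfaces with boundary.

\begin{cor}\label{cor:3}
Let $S$ and $d$ be as in Theorem \ref{thm:1}.
\begin{itemize}
\item[(a)] Every $S$-bundle with trivialized boundary over a CW complex $B$ of dimension at most $d-2$ admits a map to $B\times D$, over $B$, which is a $d$-fold branched cover on each fiber. The bound $d-2$ cannot be raised when $S$ has genus at least $d$.
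\item[(b)] For every $\M(S)$-module $V$, the map $H_i(\Hur(S);V)\to H_i(\M(S);V)$ is an isomorphism for $i\leq d-3$ and is onto for $i=d-2$.
\end{itemize}
\end{cor}

\subsubsection*{Proof strategies}
The starting point is the mechanism of \cite{BMZ}, which goes back to \cite{Hil,Zud}: with the help of extra sheets, curves on the covering surface can be made to lie over arcs ending at branch points. We apply this idea to all arc systems at once. A \textsl{tether} is an arc from $\partial D$ to a simple branch point, and it lifts to a proper arc of $S$. The non-separating systems of arcs that arise in this way form a semi-simplicial set $Y(S)$. By cutting covers along tethers, we compare $X(S)$ with $Y(S)$ and with the spaces of covers of simpler surfaces.

When $d\geq b_1(S)$, the Riemann--Roch theorem makes $X(S)$ contractible, and the comparison shows that $Y(S)$ is highly connected. The main step, Proposition \ref{prop:Y}, carries this information to smaller $d$. We borrow one extra sheet and then give it back. Giving it back costs at most one boundary circle of the cut surface, and this accounts for the sharp range. Theorem \ref{thm:2} follows by deleting from the space of covers the hypersurface of non-simple ones.

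\subsubsection*{Historical note}
Lifting for covers of the disk was studied in \cite{BW,MM}, and generators of $\Lp$ were found in \cite{WW}. Birman and Wajnryb \cite{BW} gave normal generators of the kernel for $3$-fold covers, and Apostolakis \cite{Apo} did so for $4$-fold covers of the sphere. The closest earlier result to Theorem \ref{thm:1} is due to Bianchi \cite{Bia}, who showed that $\Hur(S)\to B\M(S)$ is a homotopy equivalence for $d\geq b_1(S)$. It is the base of our induction. As in Segal's theorem on spaces of rational functions \cite{Seg}, the degree there must be at least about twice the genus.

Resolutions of Hurwitz spaces by tethers appear in \cite{EVW}, and a statement of the same kind as Lemma \ref{lem:tether}, for simple covers, is \cite[Proposition 3.2]{Wen}. For $d=2$, the complex $Y(S)$ is essentially the disordered arc complex of Harr, Vistrup and Wahl \cite{HVW}. Arc systems encoding covers of any degree are used by Licata and V\'ertesi \cite{LV}. Our proof of optimality combines the abelian cycles of Church and Farb \cite{CF} with the cup-length argument of Berstein and Edmonds \cite{BE78}.

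\subsubsection*{Outline}
Section \ref{sec:2} introduces the spaces of covers. Section \ref{sec:3} resolves them by tethers, and Section \ref{sec:4} bounds the connectivity of $Y(S)$. We prove Theorem \ref{thm:1} and Corollary \ref{cor:3} in Section \ref{sec:5}, and Theorem \ref{thm:2} in Section \ref{sec:6}.

\section{Branched covers}\label{sec:2}

A space is $(-1)$-connected if it is non-empty, and every space is $m$-connected for $m\leq-2$. A map is $m$-connected if its homotopy fibers are $(m-1)$-connected. We fix a closed interval $I\subset\partial D$. Our induction requires surfaces with marked points.

\begin{definition}[Gated surface]
A \textsl{gated surface of degree $d\geq1$} is a compact connected oriented surface $S$, together with a finite set $Q\subset\Int S$ of marked points and $d$ disjoint closed intervals in $\partial S$, called \textsl{gates}. Every boundary circle must contain a gate. Gates are oriented as parts of $\partial S$. If $S$ has genus $g$ and $r$ boundary circles, we put
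\[b(S)=b_1(S)=2g+r-1.\]
Marked points do not contribute to $b(S)$.
\end{definition}

We equip a gated surface with an orientation-preserving $d$-fold covering $\partial S\to\partial D$ for which the gates are the components of the preimage of $I$. Every boundary covering arises in this way, and the choice made does not affect the homeomorphism type of the spaces below.

\begin{definition}[Space of covers]
The set $X(S)$ consists of the branched covers $f\colon S\to D$ extending the boundary covering, modulo precomposition with homeomorphisms isotopic to the identity rel $\partial S\cup Q$. The \textsl{special values} of $f$ are its critical values and the points of $f(Q)$. A critical value is \textsl{simple} if its preimage has exactly $d-1$ points and is disjoint from $Q$.
\end{definition}

The topology is the usual one. Choose small disjoint disks around the special values of $f$. The covers that agree with $f$ outside the preimage of these disks form a basic neighborhood of $f$. Each component of that preimage is a disk. On a component of degree $e$, the nearby covers are described by the polynomials $z^e+a_{e-2}z^{e-2}+\dots+a_0$ and by the position of the marked point, if there is one. These parameters make $X(S)$ a complex manifold of dimension $n+|Q|$, where
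\[n=d-\chi(S)=b(S)+d-1\]
is the number of critical points counted with multiplicity.

\begin{remark}\label{rmk:analytic}
Suppose that $Q=\emptyset$, and let $d_1,\dots,d_r$ be the degrees of the boundary circles. Identify $\Int D$ with $\C$. By the Riemann existence theorem, a cover is then a meromorphic function on a closed Riemann surface $C$ with poles of orders $d_1,\dots,d_r$ at points $x_1,\dots,x_r$. A choice of one gate on each circle singles out a non-zero tangent vector at each $x_i$, with respect to which the leading coefficient of the function is $1$.

Let $T(S)$ be the Teichm\"uller space of closed surfaces of genus $g$ with $r$ points and non-zero tangent vectors at them. It is contractible. Unless $S$ is a disk, $X(S)$ is the space of pairs consisting of a point of $T(S)$ and a function with these poles and leading coefficients; see \cite{Bia}. If $S$ is a disk, $X(S)$ is the space of polynomials $z^d+a_{d-2}z^{d-2}+\dots+a_0$.
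\end{remark}

\begin{lemma}[Bianchi \cite{Bia}]\label{lem:RR}
If $d\geq b(S)$, then $X(S)$ is contractible.
\end{lemma}

\begin{proof}
Forgetting $Q$ is a fiber bundle whose fiber is the universal cover of a configuration space of $\Int S$. This fiber is contractible, so we may assume that $Q=\emptyset$. The case of the disk is clear. Otherwise, the divisor $\sum(d_i-1)x_i$ has degree $d-r\geq2g-1$, so its first cohomology vanishes. Hence the functions with prescribed leading coefficients form a non-empty affine space of constant dimension, and $X(S)$ is an affine bundle over $T(S)$.
\end{proof}

Let $X^k\subset X(S)$ be the set of covers with exactly $n+|Q|-k$ distinct special values.

\begin{lemma}\label{lem:strata}
Each $X^k$ is a complex submanifold of codimension $k$, and $\bigcup_{k'\geq k}X^{k'}$ is a closed analytic subset. Nearby points of $X^k$ differ by postcomposition with a small isotopy of $D$. Every $f\in X^k$ has at least $n-2k$ simple critical values.
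\end{lemma}

\begin{proof}
Recording the special values with multiplicities gives a holomorphic map to $\Sym^{n+|Q|}(\Int D)$, which proves analyticity. If $f'$ lies in a basic neighborhood of $f$ and has as many special values as $f$, then each small disk contains just one of them. So $f'$ is obtained from $f$ by moving its special values, whose positions are local coordinates on $X^k$. Finally, a special value of multiplicity $m\geq2$ contributes $m-1$ to $k$, and it accounts for at most $m\leq2(m-1)$ of the $n$ critical points.
\end{proof}

\section{Tethers}\label{sec:3}

\begin{definition}[Tether]
A \textsl{tether} of $f\in X(S)$ is an embedded arc from the interior of $I$ to a simple critical value, whose interior lies in $\Int D$ and avoids the special values. Its preimage consists of $d-2$ slits and one proper arc through the critical point. The latter joins two different gates, and we call it the \textsl{lift} of the tether.

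A \textsl{system} of tethers is a collection of disjoint tethers, numbered in the order of their starting points along $I$. It is \textsl{non-separating} if $S$ remains connected when cut along the lifts. We let $C(f)$ be the simplicial complex of isotopy classes of non-separating systems, where starting points may slide along $I$.
\end{definition}

We need two standard results. The first is \cite[Proposition 7.2]{HW}. Let $P$ be a compact connected surface with a non-empty finite set of boundary intervals and $s$ distinguished interior points. Then the complex of isotopy classes of systems of disjoint arcs from the intervals to distinct distinguished points is $(s-2)$-connected.

The second is the link argument of \cite[Proposition 2.1]{HV}. Suppose that some simplices of a complex $K$ are declared \textsl{bad}, and that the join of two bad faces of a simplex is always bad. Let $K_0$ consist of the simplices with no bad face. For a bad simplex $\sigma$, let $G_\sigma$ consist of the simplices $\tau$ in its link such that every bad face of $\sigma*\tau$ lies in $\sigma$. If $G_\sigma$ is $(m-\dim\sigma)$-connected for all bad $\sigma$, then $(K,K_0)$ is $(m+1)$-connected.

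\begin{lemma}\label{lem:tether}
If $f$ has $s$ simple critical values, then $C(f)$ is $(s-d-1)$-connected.
\end{lemma}

\begin{proof}
We prove a more general statement by induction on $s$. Allow the covering surface to have $c\geq1$ components, and allow tethers to start on any fixed non-empty finite set of intervals of $\partial D$. Let $K$ be the complex of all systems, and let $K_0$ be the subcomplex of those whose lifts do not increase the number of components. We claim that $K_0$ is $m$-connected, where
\[m=s-d+c-2.\]

Remove small disks around the special values other than the $s$ simple ones. The first result above shows that $K$ is $(s-2)$-connected, and $s-2\geq m$ because $c\leq d$.

Call a system $\sigma$ bad if each of its lifts has two different components of the cut surface on its two sides. Joins of bad faces are bad. A system has no bad face exactly when it lies in $K_0$. Let $\sigma$ be a bad $j$-simplex. Cutting $D$ along $\sigma$ gives a disk, over which we have a $d$-fold cover with $s-j-1$ simple critical values and at least $c+1$ components. The complex $G_\sigma$ is the complex $K_0$ of this new cover, with tethers starting on the pieces of the old intervals. By induction its connectivity is at least
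\[(s-j-1)-d+(c+1)-2=m-j.\]
Therefore $(K,K_0)$ is $(m+1)$-connected, and the claim follows.
\end{proof}

Let $X_j(S)$ be the set of pairs $(f,\tau)$ with $f\in X(S)$ and $\tau$ a $j$-simplex of $C(f)$. After a small adjustment of its endpoints, a system of tethers for $f$ is also a system for every nearby cover, with isotopic lifts. This gives $X_j(S)$ a topology for which $X_j(S)\to X(S)$ is a local homeomorphism. It is Hausdorff, because non-isotopic systems remain non-isotopic when a special value splits into several. By Lemma \ref{lem:strata}, the projection is a covering map over each $X^k$. Forgetting tethers makes $X_\bullet(S)$ a semi-simplicial space, and we denote its realization by $E(S)$.

\begin{proposition}\label{prop:E}
The projection $E(S)\to X(S)$ is $(b(S)-1)$-connected.
\end{proposition}

\begin{proof}
Write $b=b(S)$. Over $X^k$ the projection is a fiber bundle with fiber $C(f)$. By Lemmas \ref{lem:strata} and \ref{lem:tether}, this fiber is $(b-2-2k)$-connected. Moreover, the maps $X_j(S)\to X(S)$ are local homeomorphisms of manifolds which commute with the face maps. So a map from a compact space to $E(S)$ can follow any sufficiently small homotopy of its projection.

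Let $\varphi\colon D^i\to X(S)$ be a map with $i\leq b-1$, together with a lift to $E(S)$ on $\partial D^i$. After a small homotopy, which the lift follows, we may assume that $\varphi$ and its restriction to the boundary are real analytic and transverse to the strata. Triangulate $D^i$ so that each open simplex is mapped into a single $X^k$. Such a simplex has dimension at most $i-2k$.

We extend the lift one simplex at a time, in order of dimension. Suppose that it is defined on $\partial\sigma$ and that $\varphi(\Int\sigma)\subset X^k$. The lift first extends over a thin collar of $\partial\sigma$ in $\sigma$. Over the rest of $\sigma$, the pulled back projection is a trivial bundle with fiber $C(f)$. The obstruction to extending is a sphere in $C(f)$ of dimension at most $i-2k-1\leq b-2-2k$, and so it vanishes.
\end{proof}

\section{Ordered arc systems}\label{sec:4}

\begin{definition}[Ordered system]
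An \textsl{ordered system} on a gated surface $S$ is a sequence $A=(a_0,\dots,a_j)$ of disjoint proper arcs in $S\setminus Q$ such that
\begin{itemize}
\item[-] each arc joins the interiors of two different gates;
\item[-] along each gate, the endpoints appear in increasing order of the indices;
\item[-] the surface $S_A$ obtained by cutting $S$ along the arcs is connected.
\end{itemize}
Let $Y_j(S)$ be the set of isotopy classes of such sequences, where endpoints may slide along the gates. Forgetting arcs defines a semi-simplicial set, whose realization is $Y(S)$.
\end{definition}

The endpoints of $A$ cut each gate into segments. We call the first one \textsl{initial} and the last one \textsl{final}. A gate containing no endpoint is both initial and final.

\begin{lemma}\label{lem:cut}
Every boundary circle of $S_A$ contains an initial segment and a final segment. With either choice of segments as gates, $S_A$ is a gated surface of degree $d$, and $b(S_A)=b(S)-j-1$.
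\end{lemma}

\begin{proof}
Walk along $\partial S_A$ in the positive direction. Since every circle of $\partial S$ contains a gate, we reach a segment of a gate. If this segment is not final, it ends at an endpoint of some $a_i$. We follow $a_i$ and, since $S$ is oriented, continue in the positive direction along another gate. The next endpoint we meet on that gate, if any, has index larger than $i$. So we eventually reach a final segment. Walking in the negative direction gives an initial one. The formula for $b(S_A)$ follows from $\chi(S_A)=\chi(S)+j+1$.
\end{proof}

Unless stated otherwise, the gates of $S_A$ are the initial segments. The lifts of a non-separating system of tethers form an ordered system. This defines locally constant maps $X_j(S)\to Y_j(S)$ that commute with the face maps.

\begin{proposition}\label{prop:fiber}
The preimage $X_A\subset X_j(S)$ of $A\in Y_j(S)$ is weakly homotopy equivalent to $X(S_A)$.
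\end{proposition}

\begin{proof}
Fix $j+1$ points in the interior of $I$. Let $\mathcal T$ be the space of systems of $j+1$ disjoint smooth arcs that start transversely at these points and have free ends in $\Int D$. Shrinking the arcs shows that $\mathcal T$ is contractible. Let $\widehat X_A\subset X(S)\times\mathcal T$ consist of the pairs $(f,\tau)$ for which $\tau$ is a system of tethers of $f$ with lifts isotopic to $A$.

The projection $\widehat X_A\to X_A$ is a Serre microfibration, since a compact family of tethers can follow a small change of the covers. Its fibers are components of spaces of arc systems in a punctured disk, and these are contractible \cite{Gra}. A Serre microfibration with weakly contractible fibers is a Serre fibration \cite[Lemma 2.2]{Wei}. So this projection is a weak equivalence.

The projection $\widehat X_A\to\mathcal T$ is locally trivial, by isotopy extension and postcomposition. It remains to identify its fiber over a fixed system $\tau$. Let $W\subset D$ be a half-disk neighborhood of $\tau$ meeting $\partial D$ in the interior of $I$. Take $d$ copies of $W$, one for each gate. Whenever $a_i$ joins two gates, slit the two corresponding copies along the $i$-th tether and glue them crosswise. By the order condition, the resulting cover of $W$ is a regular neighborhood in $S$ of the union of $A$ with subintervals of the gates.

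Every cover in the fiber agrees with this model near $\tau$, up to isotopy of $S$. Shrinking $W$ pushes the other special values into the disk $D'=\overline{D\setminus W}$, without changing the weak homotopy type of the fiber. Over $D'$ we then have an arbitrary branched cover $S_A\to D'$ with fixed boundary values, and its gates are the initial segments. Two such covers give the same point of $X(S)$ exactly when they give the same point of $X(S_A)$, because the inclusion induces an injection $\M(S_A)\to\M(S)$. So the fiber is weakly equivalent to $X(S_A)$.
\end{proof}

We will use the following fact \cite[Lemma 2.4]{ERW}.
\begin{equation}\label{eq:levelwise}
\parbox{0.85\textwidth}{\textit{A map of semi-simplicial spaces that is $(m-j)$-connected in degree $j$, for every $j$, induces an $m$-connected map of realizations.}}
\end{equation}

\begin{proposition}\label{prop:Y}
Let $S$ be a gated surface of degree $d$, and put $b=b(S)$. Then $Y(S)$ is $\min\{d-3,\,b-2\}$-connected.
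\end{proposition}

\begin{proof}
We argue by induction on $b$ and, for fixed $b$, by descending induction on $d$.

\medskip\noindent\textsl{Case 1: $d\geq b$.}
By Lemma \ref{lem:RR}, the space $X(S)$ and all the spaces $X(S_A)$ are contractible. So $E(S)\to Y(S)$ is a weak equivalence by Proposition \ref{prop:fiber} and \eqref{eq:levelwise}, and $E(S)$ is $(b-2)$-connected by Proposition \ref{prop:E}.

\medskip\noindent\textsl{Case 2: $b\geq d+1$.}
We must show that $Y(S)$ is $(d-3)$-connected. Let $S^+$ be $S$ with one more gate, placed anywhere on the boundary. By descending induction, $Y(S^+)$ is $(d-2)$-connected.

Let $Z_{i,j}\subset Y_{i+j+1}(S^+)$ be the set of ordered systems
\[(A,A')=(a_0,\dots,a_i,\;a'_0,\dots,a'_j)\]
in which the arcs of $A$ avoid the new gate. These sets form a bi-semi-simplicial set, with realization $Z$. Forgetting $A'$ and forgetting $A$ give maps
\[Y(S)\longleftarrow Z\longrightarrow Y(S^+).\]

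Fix $A'\in Y_j(S^+)$. The systems $A$ that can precede it are the ordered systems on $S^+_{A'}$ with endpoints in the initial segments of the $d$ old gates. By Lemma \ref{lem:cut}, every boundary circle of $S^+_{A'}$ contains the initial segment of one of the $d+1$ gates. Hence \emph{at most one} boundary circle is left without a gate when we discard the new one. If there is such a circle, collapse it to a marked point, which does not change the ordered systems. We obtain a gated surface $S'$ of degree $d$ with
\[b>b(S')\geq b-j-2\geq d-1-j.\]
By induction on $b$, the space $Y(S')$ is $(d-3-j)$-connected. Realizing first in the index $i$ and applying \eqref{eq:levelwise}, we see that $Z\to Y(S^+)$ is $(d-2)$-connected. Therefore $Z$ is $(d-3)$-connected.

Now fix $A\in Y_i(S)$. The systems $A'$ that can follow it are the ordered systems on $S^+_A$, with the $d+1$ final segments as gates. This is a gated surface of degree $d+1$ with first Betti number $b-i-1$. By induction on $b$, the connectivity of its complex is at least
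\[\min\{d-2,\;b-i-3\}\geq d-2-i.\]
Realizing first in the index $j$, we see that $Z\to Y(S)$ is $(d-1)$-connected. Hence $Y(S)$ is $(d-3)$-connected.
\end{proof}

\section{Connectivity of the space of covers}\label{sec:5}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
For every gated surface $S$ of degree $d$, the space $X(S)$ is $(d-3)$-connected.
\end{proposition}

\begin{proof}
We use induction on $b=b(S)$. If $b\leq d$, apply Lemma \ref{lem:RR}. Suppose that $b\geq d+1$. Every $X(S_A)$ is $(d-3)$-connected by induction, so $E(S)\to Y(S)$ is $(d-2)$-connected by Proposition \ref{prop:fiber} and \eqref{eq:levelwise}. Since $Y(S)$ is $(d-3)$-connected by Proposition \ref{prop:Y}, so is $E(S)$. Finally, $E(S)\to X(S)$ is $d$-connected by Proposition \ref{prop:E}.
\end{proof}

\subsection{The range is optimal}

\begin{proposition}\label{prop:sharp}
Suppose that $Q=\emptyset$ and that $S$ has genus $g\geq d\geq2$. There is an $S$-bundle $M$ over the torus $T^{d-1}$, with trivialized boundary, which admits no fiberwise $d$-fold branched cover of $T^{d-1}\times D$.
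\end{proposition}

\begin{proof}
Put $m=d-1$. Since $g\geq m+1$, we can choose pairwise disjoint annuli $R_i,R_i'\subset\Int S$, for $1\leq i\leq m$, with the following properties.
\begin{itemize}
\item[-] The pair $R_i,R_i'$ cuts off a subsurface $S_i$ disjoint from $\partial S$, and $S_i\cup R_i\cup R_i'\subset\Int S_{i+1}$ for $i<m$.
\item[-] The interior of $S_1$ contains a one-holed torus $S_0$.
\item[-] For each $i$, some closed curve crosses $R_i$ and $R_i'$ once each and misses $S_0$ and all the other annuli.
\end{itemize}
The last curve is dual to a map $u_i\colon S\to\R/\Z$ which is the angular coordinate on $R_i$ and $R_i'$, and which is zero on $\partial S$, on $S_0$ and on the other annuli. Let $h_i\colon S\to[0,1]$ be $1$ on $S_i$, be $0$ outside $S_i\cup R_i\cup R_i'$, and depend only on the radial coordinate in $R_i$ and $R_i'$. Let $\phi_i$ be the homeomorphism that adds $h_i$ to the angular coordinate on these two annuli and is the identity elsewhere. The $\phi_i$ commute and preserve every $h_j$. Moreover $u_i\circ\phi_i=u_i+h_i$, and $u_i\circ\phi_j=u_i$ for $j\neq i$.

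Let $M$ be the quotient of $\R^m\times S$ by the relations $(t+e_i,x)\sim(t,\phi_i(x))$. The maps $u_i(x)+t_ih_i(x)$ descend to $M$. So does a degree one map $\kappa\colon S\to T^2$ that sends the complement of $S_0$ to $0$. Together they define
\[u\colon M\longrightarrow T^{d+1},\qquad u(\partial M)=0.\]
On $T^m\times S_0$ this map is $(t,x)\mapsto(t,\kappa(x))$, so $u$ has degree $\pm1$.

Suppose that $M\to T^m\times D$ is a fiberwise $d$-fold branched cover. Applying $u$ to the preimages of a point, counted with multiplicity, defines a map
\[s\colon T^m\times D\longrightarrow\Sym^d(T^{d+1})\]
which is constant on the boundary. For a rational class $y$ of positive degree on $T^{d+1}$, let $P(y)\in H^*(\Sym^d T^{d+1};\Q)$ be the sum of its pullbacks to the $d$ factors. Then $s^*P(y)$ is the transfer of $u^*y$ \cite{Dol}. In top degree, transfer preserves evaluation on the fundamental class. So, if $y_1,\dots,y_{d+1}$ is a basis of $H^1(T^{d+1};\Q)$, then
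\[s^*P(y_1\cdots y_{d+1})\neq0\quad\text{in }H^{d+1}(T^m\times D,\,T^m\times\partial D;\Q).\]

On the other hand, there is no injection $\{1,\dots,d+1\}\to\{1,\dots,d\}$. Inclusion--exclusion over the partitions of $\{1,\dots,d+1\}$ therefore expresses $d!\,P(y_1\cdots y_{d+1})$ as a linear combination of products of at least two classes $P(y)$. All products vanish in the cohomology of the pair $(T^m\times D,T^m\times\partial D)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1} and Corollary \ref{cor:3}]
A homeomorphism of $S$ that preserves a branched cover and fixes $\partial S$ is the identity. So $X(S)\to\Hur(S)$ is a principal $\M(S)$-covering, and $X(S)$ is the homotopy fiber of $\Hur(S)\to B\M(S)$. Proposition \ref{prop:lower} now gives the first part of the theorem and part (b) of the corollary.

The map $\Hur(S)\to B\M(S)$ classifies the tautological family of covers. If $X(S)$ is $(m-1)$-connected, then the classifying map of any $S$-bundle over a complex of dimension at most $m$ lifts to $\Hur(S)$, and the lift makes the bundle a fiberwise cover. Taking $m=d-2$ gives the existence statement in (a). Taking $m=d-1$ and applying Proposition \ref{prop:sharp} gives the two optimality statements.
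\end{proof}

\begin{remark}
We have not decided whether the range is optimal when $g<d<b(S)$.
\end{remark}

\section{The kernel of the lifting homomorphism}\label{sec:6}

\begin{definition}[Lifting homomorphism]\label{def:lift}
Let $p$ be a connected simple cover of $D$ or $S^2$, of degree $d\geq3$ and with $n$ branch points. A braid on these points is \textsl{liftable} if a homeomorphism representing it lifts to the covering surface. For covers of the disk, the lift is required to fix the boundary pointwise. The lift is unique, and $\lambda_p$ sends the braid to its isotopy class.
\end{definition}

For a closed oriented surface $F$ of genus at least two, we define $X(F)$ as the space of $d$-fold branched covers $F\to S^2$ up to isotopy of $F$, with the same local charts as before. Equivalently, it is the space of pairs consisting of a point of Teichm\"uller space and a holomorphic map of degree $d$ to the Riemann sphere. In the next lemma, $X$ stands for either $X(S)$, with $Q=\emptyset$, or $X(F)$.

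\begin{lemma}\label{lem:pi1}
There is an isomorphism $\pi_1(X,p)\cong\ker\lambda_p/N_p$.
\end{lemma}

\begin{proof}
The open set $X^0$ of simple covers is a covering space of the space of configurations of $n$ points in the base. Lifting a braid $\beta$ to a path starting at $p$ leads to the cover $\beta\circ p$. This is the same point of $X$ exactly when $\beta$ lifts to a homeomorphism isotopic to the identity. So $\pi_1(X^0,p)=\ker\lambda_p$.

The complement of $X^0$ is the union of the smooth hypersurface $X^1$ and an analytic set of complex codimension at least two. Hence $\pi_1(X^0)\to\pi_1(X)$ is onto, and its kernel is generated by the meridians of $X^1$, joined to $p$ by arbitrary paths. There are two kinds of points in $X^1$.
\begin{itemize}
\item[-] Two distinct critical points have the same value. The difference of their values is a normal coordinate, and a meridian is a full twist of two branch points with disjoint transpositions.
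\item[-] There is a point of local degree three. In the local model $z^3+a_1z+a_0$, the coefficient $a_1$ is a normal coordinate, and the difference of the critical values is proportional to $a_1^{3/2}$. A meridian is the cube of a half twist of two branch points with non-commuting transpositions.
\end{itemize}
Transporting the short arc between the two branch points back to $p$ shows that every meridian is one of the generators of $N_p$. Conversely, shrinking the arc $\alpha$ of a generator of $N_p$ exhibits that generator as a meridian.
\end{proof}

\subsection{Case 1: covers of the disk}

\begin{proof}[Proof of Theorem \ref{thm:2}(a)]
For $d\geq4$, the space $X(S)$ is simply connected by Theorem \ref{thm:1}. So $\ker\lambda_p=N_p$ by Lemma \ref{lem:pi1}. Since $X(S)$ is connected, so is $X^0$. For $\phi\in\M(S)$, a path in $X^0$ from $p$ to $p\circ\phi$ projects to a braid that lifts to $\phi$. Hence $\lambda_p$ is onto.
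\end{proof}

\begin{remark}
The hypothesis $d\geq4$ is necessary. For $d=3$ and $g\geq3$, Theorem \ref{thm:1} and Lemma \ref{lem:pi1} show that $N_p$ is a proper subgroup of $\ker\lambda_p$.
\end{remark}

\subsection{Case 2: covers of the sphere}

By \cite{Han} there is a central extension
\begin{equation}\label{eq:hansen}
0\longrightarrow\Z/2d\longrightarrow\pi_1\Map_d(F,S^2)\longrightarrow H^1(F;\Z)\longrightarrow0,
\end{equation}
in which $\Z/2d$ is the image of $\pi_3(S^2)$.

\begin{proof}[Proof of Theorem \ref{thm:2}(b)]
A smooth trivialization of the universal curve over Teichm\"uller space defines a map $X(F)\to\Map_d(F,S^2)$. By Lemma \ref{lem:pi1}, it is enough to show that this map induces an isomorphism on $\pi_1$.

Let $U\subset X(F)$ be the set of covers for which $\infty$ is a regular value. Such a cover has $d$ simple poles, and its principal part at each pole is a non-zero tangent vector. Let $V$ be the bundle over Teichm\"uller space whose fiber is the space of $d$ unordered distinct points with non-zero tangent vectors. Then $\pi_1(V)$ is the framed braid group $\Gamma$ of $F$ on $d$ strands.

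Let $S$ be $F$ minus $d$ open disks, with one gate on each boundary circle. The universal cover of $V$ is $T(S)$, and by Remark \ref{rmk:analytic} its pullback along the natural map $U\to V$ is $X(S)$. Since $X(S)$ is simply connected, $U$ is connected and $\pi_1(U)\cong\Gamma$.

The complement of $U$ is a hypersurface, so $G=\pi_1X(F)$ is a quotient of $\Gamma$. A meridian of the locus where $\infty$ is a simple critical value is trivial in $G$. In the local model $1/(z^2-a)$, this meridian exchanges two poles by a half twist, and also turns their vectors. Let $t_1,\dots,t_d\in\Gamma$ be the full rotations of the $d$ vectors. Conjugation in $\Gamma$ permutes the $t_i$ as it permutes the strands. Since the meridian and all its conjugates are trivial in $G$, the $t_i$ have a common image $t\in G$, which is central.

The group $G/\langle t\rangle$ is a quotient of the braid group of $F$ in which a half twist is trivial. Killing the half twists in that braid group gives $\pi_1\Sym^d(F)=H_1(F;\Z)$. So $G/\langle t\rangle$ is a quotient of $H_1(F;\Z)$. Next, the loop $\theta\mapsto e^{i\theta}p$ turns each vector once, so it represents $t^d$; here we may assume that $p\in U$. This loop is the orbit of a loop in $SO(3)$. Hence $t^{2d}=1$.

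By the Pontryagin--Thom construction, the composite $\Gamma\to G\to\pi_1\Map_d(F,S^2)$ sends a framed braid to the loop of maps having that braid as the framed preimage of $\infty$. It therefore sends $t_1$ to a generator of $\Z/2d$ in \eqref{eq:hansen}. It sends any framed braid to an element whose image in $H^1(F;\Z)$ is, up to a fixed sign, the Poincar\'e dual of the class traced by the strands. Thus $\langle t\rangle\to\Z/2d$ and $G/\langle t\rangle\to H^1(F;\Z)$ are both isomorphisms, and so is $G\to\pi_1\Map_d(F,S^2)$.
\end{proof}

\end{document}
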